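\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\def\twr{\mbox{\rm twr}}

\title{The exponent of off-diagonal semi-algebraic Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $R^{d,t}_k(s,n)$ be the least $N$ such that every $k$-ary semi-algebraic relation of complexity at most $t$ on $N$ points of $\RR^d$ has a clique of size $s$ or an independent set of size $n$. We prove that for fixed $d,t$ and $s\geq 4$,
$$R^{d,t}_3(s,n)\leq 2^{O((\log n)^{s-2}\log\log n)}.$$
This quasi-polynomial bound improves Suk's bound of $2^{2^{O(\sqrt{\log n\log\log n})}}$. The exponent $s-2$ is best possible: for every $s\geq 4$ and $\epsilon>0$ there are $d,t$ such that $R^{d,t}_3(s,n)\geq 2^{(\log n)^{s-2-\epsilon}}$ for all large $n$. This improves a lower bound of Jin and Tomon. The construction rests on semi-algebraic graphs that nearly attain the Erd\H os--Szekeres bound. As an application, we obtain a new estimate for one-sided families of hyperplanes.
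\end{abstract}

\section{Introduction}

\textbf{Classical Ramsey numbers.} In a $k$-uniform hypergraph, a set of vertices is a \emph{clique} if all of its $k$-element subsets are edges, and it is \emph{independent} if none of them is. We write $R_k(s,n)$ for the least number of vertices that forces a clique of size $s$ or an independent set of size $n$. In the \emph{off-diagonal} case, $s$ is fixed and $n$ grows. For graphs, Erd\H os and Szekeres \cite{es} proved that
\begin{equation}\label{esbound}
R_2(s,n)\leq \binom{s+n-2}{s-1}=O(n^{s-1}),
\end{equation}
and Brada\v c \cite{bradac} recently showed that this is tight up to a polylogarithmic factor. For triple systems, $R_3(s,n)=2^{n^{\Theta(1)}}$ for every fixed $s\geq 4$ (see \cite{eh,rado}). Bounds for larger $k$ involve the tower function, given by $\twr_1(x)=x$ and $\twr_{i+1}(x)=2^{\twr_i(x)}$.

\medskip

\noindent\textbf{Semi-algebraic setting.} A subset of a Euclidean space has \emph{complexity} at most $t$ if it is described by a Boolean combination of at most $t$ inequalities $f\geq 0$, where each $f$ is a real polynomial of degree at most $t$. Let $P\subset\RR^d$ be finite. A relation $E\subset\binom Pk$ is \emph{semi-algebraic of complexity at most $t$} if there is a set $E^*\subset\RR^{kd}$ of complexity at most $t$ such that, for distinct $p_1,\ldots,p_k\in P$,
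$$\{p_1,\ldots,p_k\}\in E\quad\Leftrightarrow\quad (p_1,\ldots,p_k)\in E^*.$$
One often orders $P$ and asks for this equivalence on increasing $k$-tuples only. That version reduces to ours, with slightly larger $d$ and $t$, by storing the position of each point in an extra coordinate. Let $R_k^{d,t}(s,n)$ be the Ramsey number $R_k(s,n)$ restricted to such relations.

Alon, Pach, Pinchasi, Radoi\v ci\'c, and Sharir \cite{noga} proved that for $n\geq 2$,
\begin{equation}\label{semi2}
R_2^{d,t}(n,n)\leq n^{C},
\end{equation}
where $C=C(d,t)$. Conlon, Fox, Pach, Sudakov, and Suk obtained the following recursion.

\begin{theorem}[\cite{cfpss}]\label{rec}
Let $k\geq 3$ and $M=R^{d,t}_{k-1}(s-1,n-1)$. Then $R^{d,t}_k(s,n)\leq 2^{CM\log M}$, where $C=C(k,d,t)$.
\end{theorem}

This gives $R_3^{d,t}(n,n)\leq 2^{n^{O(1)}}$, which is of the right form. The off-diagonal case has been much less clear. For $d=1$, a quasi-polynomial bound on $R^{d,t}_3(s,n)$ was proved in \cite{cfpss}, and a polynomial bound was conjectured there for every $d$. Jin and Tomon \cite{jt} disproved this conjecture. To our knowledge, the best bounds for fixed $s\geq 4$ have been
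\begin{equation}\label{old}
2^{(\log n)^{4/3-o(1)}}\leq R_3^{d,t}(s,n)\leq 2^{2^{O(\sqrt{\log n\log\log n})}}.
\end{equation}
The lower bound, which holds for suitable $d$ and $t$, is that of Jin and Tomon, and the upper bound is due to Suk \cite{suk}. Our main result is a quasi-polynomial upper bound in every dimension.

\begin{theorem}\label{main}
For fixed integers $d,t\geq 1$ and $s\geq 4$, we have
$$R_3^{d,t}(s,n)\leq 2^{O((\log n)^{s-2}\log\log n)}.$$
More precisely, there is a constant $c=c(d,t)$ such that for all $s\geq 4$ and $n\geq 2$,
$$R_3^{d,t}(s,n)\leq (2M)^{cM},\qquad\mbox{where}\quad M=\binom{s+\lceil\log n\rceil-3}{s-2}.$$
\end{theorem}

We also show that the exponent $s-2$ cannot be lowered for any $s$.

\begin{theorem}\label{lower}
For every $s\geq 4$ and $\epsilon>0$ there are $d$ and $t$ such that, for all sufficiently large $n$,
$$R_3^{d,t}(s,n)\geq 2^{(\log n)^{s-2-\epsilon}}.$$
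\end{theorem}

\noindent Together, the two theorems give
$$\sup_{d,t}\ \limsup_{n\to\infty}\ \frac{\log\log R_3^{d,t}(s,n)}{\log\log n}=s-2\qquad\mbox{for every } s\geq 4.$$
The parameters $d$ and $t$ in Theorem \ref{lower} cannot be chosen independently of $s$. This follows from our next bound, which covers the whole range of $s$ and contains the diagonal bound of \cite{cfpss} for $k=3$.

\begin{theorem}\label{alls}
For $d,t\geq 1$ there is a constant $C=C(d,t)$ such that for all $s\geq 4$ and $n\geq 2$,
$$R_3^{d,t}(s,n)\leq 2^{(s+\log n)^C}.$$
\end{theorem}

\noindent Applying Theorem \ref{rec} repeatedly, we can replace the $n^{o(1)}$ in Suk's bound $\twr_{k-1}(n^{o(1)})$ by a power of $\log n$.

\begin{corollary}\label{cor}
For fixed $d,t\geq 1$, $k\geq 3$, and $s\geq k+1$, we have
$$R_k^{d,t}(s,n)\leq \twr_{k-1}\left(O((\log n)^{s-k+1}\log\log n)\right).$$
Moreover, $R_k^{d,t}(s,n)\leq\twr_{k-1}((s+\log n)^C)$ for all $s,n\geq k+1$, where $C=C(k,d,t)$.
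\end{corollary}

The proof in \cite{suk} finds many disjoint subsets with all triples of them homogeneous, and each round of this process reduces $N$ points to a small power of $N$. We instead build a random binary tree of subsets, and ask for homogeneity only along a typical path from the root to a leaf. Each level then costs a factor that is polynomial in the depth of the tree. On the resulting tree we run the induction behind (\ref{esbound}).

\medskip

\noindent\textbf{Semi-algebraic Ramsey graphs.} The lower bound in (\ref{old}) comes from stepping up a graph of Suk and Tomon \cite{st}, which shows that $R_2^{d,t}(3,n)=\Omega(n^{4/3})$ for some $d,t$. See Tomon \cite{tomon} for recent geometric constructions of triangle-free graphs with small independence number. We deduce Theorem \ref{lower} in the same way from the following result, which nearly matches (\ref{esbound}) for every $s$.

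\begin{theorem}\label{graphs}
For every $s\geq 3$ and $\epsilon>0$ there are $d$ and $t$ such that $R_2^{d,t}(s,n)\geq n^{s-1-\epsilon}$ for all sufficiently large $n$.
\end{theorem}

\noindent The proof starts from Brada\v c's graph \cite{bradac}, which is defined over a finite field. We show that it has a semi-algebraic spanning subgraph whose independence number is only slightly larger.

\medskip

\noindent\textbf{Organization.} Section \ref{cutsec} derives a sampling lemma from the Cutting Lemma, and Section \ref{treesec} uses it to find a tree structure in any ternary semi-algebraic relation. Theorems \ref{main} and \ref{alls} are proved in Section \ref{proofsec}, and Section \ref{oshsec} contains the application to hyperplanes. Theorems \ref{lower} and \ref{graphs} are proved in Section \ref{lowersec}. The last section lists some questions that remain open.

Logarithms are to base 2. We write $[m]=\{1,\ldots,m\}$, and $\alpha(G)$ denotes the independence number of a graph $G$. The constants $c_1,c_2,\ldots$ depend only on $d$ and $t$.

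\section{Random cells in $\RR^d$}\label{cutsec}

We need three standard facts. The first is quantifier elimination (see \cite{basu}): a set defined by a first-order formula of bounded length, from sets of bounded complexity in bounded dimension, has bounded complexity. The second is the following form of the Milnor--Thom theorem (see \cite[Chapter 6]{mat}).

\begin{theorem}[Milnor--Thom]\label{milnor}
Any $m\geq 1$ real polynomials of degree at most $t$ in $v$ variables have at most $(50tm)^v$ sign patterns.
\end{theorem}

We say that a set $S$ \emph{crosses} a set $\Delta$ if $\Delta$ meets both $S$ and its complement. The third fact is due to Chazelle, Edelsbrunner, Guibas, and Sharir \cite{chazelle}; see also \cite[Section 2]{fps}.

\begin{lemma}[Cutting Lemma]\label{cut}
Let $\Sigma$ be a finite multiset of zero sets of polynomials of degree at most $t$ on $\RR^d$, and let $1\leq r\leq|\Sigma|$ be an integer. Then $\RR^d$ can be partitioned into at most $c_1r^{2d}$ connected sets of complexity at most $c_1$, each of which is crossed by at most $|\Sigma|/r$ members of $\Sigma$.
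\end{lemma}

The next lemma is a minimax version of the reweighting argument used to construct simplicial partitions (compare \cite[Section 2]{suk}).

\begin{lemma}\label{cell}
Let $Q\subset\RR^d$ be finite and nonempty, let $\mathcal S$ be a finite family of subsets of $\RR^d$ of complexity at most $t$, and let $r\geq 1$ be an integer. There is a random set $\Delta\subset\RR^d$, taking finitely many values, such that
\begin{enumerate}
\item $\Delta$ always has complexity at most $c_2$ and satisfies $|\Delta\cap Q|\geq |Q|/(c_2r^{2d})$, and
\item each $S\in\mathcal S$ crosses $\Delta$ with probability at most $1/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $c_2=c_1t^{2d}$, and call a set \emph{admissible} if it has the first property. Consider the game in which one player chooses $S\in\mathcal S$, the other chooses an admissible $\Delta$, and the first player wins if $S$ crosses $\Delta$. Only finitely many crossing patterns occur, so this is a finite game with a 0-1 payoff matrix. By the minimax theorem, it is enough to find, for each rational probability distribution on $\mathcal S$, an admissible set that is crossed with probability at most $1/r$.

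Represent the distribution by a multiset of $m\geq r$ members of $\mathcal S$. Let $\Sigma$ consist of the $tm$ zero sets of their defining polynomials, and apply Lemma \ref{cut} with parameter $tr$. A cell containing the most points of $Q$ is admissible, and it is crossed by at most $m/r$ members of $\Sigma$. A polynomial whose zero set does not cross a connected set has constant sign on it. Hence at most $m/r$ of the $m$ sets cross this cell.
\end{proof}

For the rest of this section and the next two, $P\subset\RR^d$ is finite and $E\subset\binom P3$ is semi-algebraic of complexity at most $t$. Members of $E$ are called \emph{edges}. A triple $(A,B,C)$ of disjoint subsets of $P$ is \emph{homogeneous} if the triples with one point in each set are all edges or all non-edges.

The point of the following lemma is that the distribution assigned to one set does not depend on the other two. It is close in spirit to the oblivious regularity lemma of Tidor and Yu \cite{ty}, and quantifier elimination is used in a similar way by Fox, Pach, and Suk \cite{fps}.

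\begin{lemma}\label{sample}
Let $r\geq 2$ be an integer. To every nonempty $Q\subset P$ one can assign a probability distribution $\mu_Q$ on the subsets of $Q$ of size at least $|Q|/r^{c_3}$, with the following property. If $Q_1,Q_2,Q_3\subset P$ are disjoint and nonempty, and the sets $X_i$ are drawn independently from $\mu_{Q_i}$, then $(X_1,X_2,X_3)$ is homogeneous with probability at least $1-5/r$.
\end{lemma}

\begin{proof}
Let $E^*\subset\RR^{3d}$ be the set defining $E$, and let $F$ range over $E^*$ and its complement. We define finite families $\mathcal S_1,\mathcal S_2,\mathcal S_3$ in turn. Once $\mathcal S_i$ is defined, we fix for each nonempty $Q\subset P$ a distribution $\nu_{i,Q}$ given by Lemma \ref{cell} for $Q$, $\mathcal S_i$, and $r$. We let $\mathcal C_i$ be the finite union of the supports of these distributions. The families consist of the following sets:
$$\begin{array}{lll}
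\mathcal S_1: & \{z: (p,q,z)\in E^*\}, & p,q\in P;\\[2pt]
\mathcal S_2: & \{y: \{p\}\times\{y\}\times W\subset F\}, & p\in P,\ W\in\mathcal C_1;\\[2pt]
\mathcal S_3: & \{x: \{x\}\times V\times W\subset F\}, & V\in\mathcal C_2,\ W\in\mathcal C_1.
\end{array}$$
By Lemma \ref{cell} and quantifier elimination, the members of $\mathcal S_1,\mathcal C_1,\mathcal S_2,\mathcal C_2,\mathcal S_3$ successively have complexity bounded in terms of $d$ and $t$.

To sample from $\mu_Q$, draw $W$ from $\nu_{1,Q}$, then $V$ from $\nu_{2,Q\cap W}$, and then $U$ from $\nu_{3,Q\cap W\cap V}$. The outcome is $Q\cap W\cap V\cap U$, which has at least $|Q|/r^{c_3}$ points if $c_3$ is large enough.

Let $W_i,V_i,U_i$ be the sets drawn for $X_i$. Let $p$ and $q$ be the first points of $X_1$ and $X_2$ in some fixed ordering of $P$. Consider the following events.
\begin{enumerate}
\item[(a)] The member of $\mathcal S_1$ given by $(p,q)$ crosses $W_3$.
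\item[(b)] One of the two members of $\mathcal S_2$ given by $(p,W_3)$ crosses $V_2$.
\item[(c)] One of the two members of $\mathcal S_3$ given by $(V_2,W_3)$ crosses $U_1$.
\end{enumerate}
Conditioning on the first two samples shows that (a) has probability at most $1/r$. Conditioning on the first and third samples and on $W_2$ shows that (b) has probability at most $2/r$. Conditioning on the last two samples and on $W_1,V_1$ gives the same bound for (c).

Suppose that none of these events occurs. Since (a) fails, $\{p\}\times\{q\}\times W_3\subset F$ for one of the two choices of $F$. Since $q\in V_2$ and (b) fails, $\{p\}\times V_2\times W_3\subset F$. Since $p\in U_1$ and (c) fails, $U_1\times V_2\times W_3\subset F$. This product contains $X_1\times X_2\times X_3$.
\end{proof}

\section{Canonical trees}\label{treesec}

By a \emph{tree} we mean a nonempty set $X$ whose elements are labeled by distinct binary strings of the same length. A \emph{subtree} is any nonempty subset, with the inherited labels. If $|X|\geq 2$, the first digit in which the labels do not all agree divides $X$ into two \emph{sides} $X_0$ and $X_1$. The \emph{splits} of $X$ are the pair $(X_0,X_1)$ together with, recursively, the splits of $X_0$ and of $X_1$. Any two elements of $X$ are separated by exactly one split. Every split of a subtree $Y$ is the \emph{trace} $(A_0\cap Y,A_1\cap Y)$ of a split $(A_0,A_1)$ of $X$.

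A single element is a \emph{perfect tree of height $0$}. A tree is \emph{perfect of height $h$} if both of its sides are perfect of height $h-1$; it then has $2^h$ elements. The next two lemmas are well known (see \cite{almm,pst} for these and closely related statements).

\begin{lemma}\label{pigeon}
Let $a,b\geq 1$, and color the splits of a perfect tree of height $a+b-1$ red and blue. Then there is a perfect subtree of height $a$ whose splits are traces of red splits, or one of height $b$ whose splits are traces of blue splits.
\end{lemma}

\begin{proof}
By symmetry, assume that the top split is red. If $a=1$, take one element from each side. Otherwise, by induction, each side contains a red subtree of height $a-1$ or a blue subtree of height $b$. If both contain a red one, take their union.
\end{proof}

\begin{lemma}\label{sauer}
A set $X\subset\{0,1\}^D$ with no perfect subtree of height $m$ has at most $\sum_{i<m}\binom Di$ elements.
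\end{lemma}

\begin{proof}
This is clear if $m=0$ or $D=0$. Otherwise, divide $X$ into two parts according to the first digit. Neither part has a perfect subtree of height $m$, and at most one has a perfect subtree of height $m-1$. Now use induction on $D$ and Pascal's identity.
\end{proof}

Call a tree $X\subset P$ \emph{canonical} if $(A_{1-\sigma},B_0,B_1)$ is homogeneous whenever $(A_0,A_1)$ is a split of $X$, $\sigma\in\{0,1\}$, and $(B_0,B_1)$ is a split of $A_\sigma$. Subtrees of a canonical tree are canonical.

\begin{theorem}\label{tree}
If $m\geq 1$ and $|P|\geq(2m)^{c_4m}$, then $P$ contains a canonical perfect tree of height $m$.
\end{theorem}

\begin{proof}
Let $D=2m$ and $r=5D^2$, and take the distributions $\mu_Q$ from Lemma \ref{sample}. We choose $c_4$ so large that $|P|\geq(3r^{c_3})^D$.

We define a random set $P_u$ for every binary string $u$ of length at most $D$, starting with $P_\emptyset=P$. Given $P_u$ with $|u|<D$, divide it by a fixed rule into two parts $Q_{u0},Q_{u1}$ whose sizes differ by at most one. Then draw $P_{u0}$ from $\mu_{Q_{u0}}$ and $P_{u1}$ from $\mu_{Q_{u1}}$, using fresh randomness for each draw. By induction $|P_u|\geq(3r^{c_3})^{D-|u|}$, so all of these sets are nonempty.

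Let $|v|<D$, and let $u\sigma$ be a prefix of $v$, possibly $v$ itself, where $\sigma\in\{0,1\}$. Write $\bar\sigma=1-\sigma$, and consider the triple
\begin{equation}\label{triple}
(P_{u\bar\sigma},P_{v0},P_{v1}).
\end{equation}
Condition on the sets $P_w$ for all prefixes $w$ of $v$, including $v$. This determines the disjoint sets $Q_{u\bar\sigma},Q_{v0},Q_{v1}$. The three sets in (\ref{triple}) are then independent samples from the corresponding distributions. So (\ref{triple}) fails to be homogeneous with probability at most $5/r$.

Call $\beta\in\{0,1\}^D$ \emph{good} if all $\binom D2$ triples (\ref{triple}) in which $v$ is a prefix of $\beta$ are homogeneous. Each $\beta$ is good with probability at least $1-\binom D2\cdot\frac5r>\frac12$. Fix an outcome with at least $2^{D-1}$ good strings. For each good $\beta$, choose a point of $P_\beta$ and label it $\beta$. These points are distinct, and they form a tree $X$.

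Let $(A_0,A_1)$ be a split of $X$, and let $(B_0,B_1)$ be a split of $A_\sigma$. These are the traces of $(P_{u0},P_{u1})$ and $(P_{v0},P_{v1})$ for some $u$ and $v$, where $u\sigma$ is a prefix of $v$ and $v$ is a prefix of a good string. Hence $X$ is canonical. Finally, $|X|\geq 2^{2m-1}>\sum_{i<m}\binom{2m}{i}$, so $X$ has a perfect subtree of height $m$ by Lemma \ref{sauer}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{alls}}\label{proofsec}

The following lemma is an off-diagonal Ramsey theorem for trees. See \cite{fhmst} for general Ramsey theorems of this kind.

\begin{lemma}\label{estree}
Let $s\geq 3$ and $h\geq 1$. Every canonical perfect tree of height $f(s,h)=\binom{s+h-3}{s-2}$ contains a clique of size $s$ or an independent perfect subtree of height $h$.
\end{lemma}

\begin{proof}
We use induction on $s+h$. We have $f(3,h)=h$, and a tree with no clique of size $3$ is itself independent. We also have $f(s,1)=1$, and any two points are independent.

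Now let $s\geq 4$ and $h\geq 2$. Suppose that $X$ is a canonical perfect tree of height $f(s,h)$ containing neither of the two required sets. Fix $\sigma\in\{0,1\}$. For each split $(B_0,B_1)$ of $X_\sigma$, the triple $(X_{1-\sigma},B_0,B_1)$ is homogeneous. Color the split red if this triple consists of edges, and blue otherwise. The height of $X_\sigma$ is $f(s-1,h)+f(s,h-1)-1$, so Lemma \ref{pigeon} gives two cases.

\medskip

\noindent\emph{Case 1.} There is a red perfect subtree of height $f(s-1,h)$. By induction, it contains a clique $K$ of size $s-1$. Any two points of $K$ are separated by a red split, so they form an edge with every point of $X_{1-\sigma}$. Adding one such point to $K$ gives a clique of size $s$, a contradiction.

\medskip

\noindent\emph{Case 2.} There is a blue perfect subtree of height $f(s,h-1)$. By induction, it contains an independent perfect subtree $Y_\sigma$ of height $h-1$. Any two points of $Y_\sigma$ are separated by a blue split, so they form no edge with a point of $X_{1-\sigma}$.

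\medskip

Thus Case 2 holds for both values of $\sigma$. But then $Y_0\cup Y_1$ is an independent perfect subtree of height $h$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $h=\lceil\log n\rceil$, so that $M=f(s,h)$. If $|P|\geq(2M)^{c_4M}$, then $P$ contains a canonical perfect tree of height $M$ by Theorem \ref{tree}. By Lemma \ref{estree}, there is a clique of size $s$ or an independent set of size $2^h\geq n$. For fixed $s$ we have $M=O((\log n)^{s-2})$, which gives the first bound.
\end{proof}

For Theorem \ref{alls} we pass to a subtree in which all splits on the same level behave alike. The pigeonhole argument resembles the construction of layered sets in \cite[Section 5]{fps}.

Number the levels of the splits of a perfect tree of height $k$ by $1,\ldots,k$, starting at the top. Let $O\subset P$ be disjoint from a tree $X$. We say that $X$ is \emph{canonical over $O$} if it is canonical, and $(\{z\},B_0,B_1)$ is homogeneous for every $z\in O$ and every split $(B_0,B_1)$ of $X$. A perfect tree $Y$ of height $k$ is \emph{uniform over $O$} if there are sets $O_1,\ldots,O_k\subset O$ and graphs $G_0,G_1$ on $[k]$ with the following properties.
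\begin{enumerate}
\item If $z\in O$ and $(B_0,B_1)$ is a split on level $j$, then a triple in $\{z\}\times B_0\times B_1$ is an edge if and only if $z\in O_j$.
\item If $(A_0,A_1)$ is a split on level $i$, and a split $(B_0,B_1)$ of $A_\sigma$ lies on level $j$ of $Y$, then a triple in $A_{1-\sigma}\times B_0\times B_1$ is an edge if and only if $ij\in G_\sigma$.
\end{enumerate}
We call $(O_1,\ldots,O_k,G_0,G_1)$ the \emph{type} of $Y$ over $O$.

Let $y^\sigma\in Y$ be the point reached by always taking side $\sigma$, and let $y_i^\sigma\in Y$ be a point separated from $y^\sigma$ on level $i$. Then
\begin{equation}\label{reps}
ij\in G_\sigma\ \Leftrightarrow\ \{y_i^\sigma,y_j^\sigma,y^\sigma\}\in E,\qquad\qquad z\in O_j\ \Leftrightarrow\ \{z,y_j^0,y^0\}\in E.
\end{equation}
So for fixed $O$, the type is determined by the signs of at most $tk(|O|+k)$ polynomials in the $(2k+2)d$ coordinates of these points. Given $m\geq 1$, put $\ell=c_5m^2$, where $c_5$ is a large integer. By Theorem \ref{milnor}, if $k\leq m$ and $|O|\leq m\ell$, then the number of types of height $k$ over $O$ is at most
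\begin{equation}\label{types}
\left(50t^2m^2(\ell+1)\right)^{(2m+2)d}<2^\ell.
\end{equation}

\begin{lemma}\label{uniform}
Let $0\leq k\leq m$ and $|O|\leq(m-k)\ell$. Every perfect tree $X$ of height $k\ell$ that is canonical over $O$ has a perfect subtree of height $k$ that is uniform over $O$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. The top $\ell$ levels divide $X$ into $2^\ell$ perfect trees $X^w$ of height $(k-1)\ell$. For each $w$, form $O^w$ by adding to $O$ one point from the opposite side of each of the $\ell$ splits above $X^w$. Then $X^w$ is canonical over $O^w$. By induction, it has a perfect subtree $Y^w$ of height $k-1$ that is uniform over $O^w$, and hence over $O$.

By (\ref{types}), two of these subtrees, $Y^w$ and $Y^{w'}$, have the same type over $O$. Their union $Y$ is perfect of height $k$. Equality of the types gives property 1 for $j\geq 2$ and property 2 for $i\geq 2$. Property 1 for $j=1$ holds because $X$ is canonical over $O$.

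It remains to check property 2 for $i=1$. Let $(A_0,A_1)$ be the split of $X$ with, say, $Y^w\subset A_0$ and $Y^{w'}\subset A_1$. The set $O^w$ contains a point $z\in A_1$. Let $(B_0,B_1)$ be a split of $Y^w$. As $X$ is canonical, the triples in $Y^{w'}\times B_0\times B_1$ are edges exactly when those in $\{z\}\times B_0\times B_1$ are. As $Y^w$ is uniform over $O^w$, this depends only on the level of $(B_0,B_1)$. This defines the neighbors of $1$ in $G_0$, and its neighbors in $G_1$ are defined symmetrically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alls}]
Let $h=\max\{s,\lceil\log n\rceil\}$ and $m=h^{C^2}$, where $C$ is a positive integer for which (\ref{semi2}) holds. Suppose that $P$ has at least $(2m\ell)^{c_4m\ell}=2^{h^{O(1)}}$ points and no clique of size $s$. By Theorem \ref{tree} and Lemma \ref{uniform}, it contains a perfect tree $Y$ of height $m$ that is uniform over the empty set. Let $G_0,G_1$ be its graphs.

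By (\ref{reps}), each $G_\sigma$ is a semi-algebraic graph of complexity at most $t$ on the points $y_i^\sigma\in\RR^d$. It has no clique of size $s-1$, since by property 2 the corresponding points and $y^\sigma$ would form a clique of size $s$ in $E$. Two applications of (\ref{semi2}) now give a set $I\subset[m]$ of size $h$ that is independent in both graphs. Take the $2^h\geq n$ points of $Y$ that lie on side $0$ at every level outside $I$. By property 2, they form an independent set.
\end{proof}

\section{Application: One-sided hyperplanes}\label{oshsec}

Consider families of hyperplanes in $\RR^d$ in which every $d$ members meet in a single point, called a \emph{vertex}, and no vertex lies on the hyperplane $x_d=0$. Let $OSH_d(s,n)$ be the least $N$ such that every such family of size $N$ has $s$ members all of whose vertices lie above $x_d=0$, or $n$ members all of whose vertices lie below it. For $d\geq 3$, Conlon et al.~\cite{cfpss} proved that $OSH_d(s,n)\leq\twr_{d-1}(O(sn\log n))$. For fixed $s$, Suk \cite{suk} improved this to $\twr_{d-1}(n^{o(1)})$.

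As in those papers, encode each hyperplane by the $d+1$ coefficients of its equation. By Cramer's rule, the side on which a vertex lies is given by the sign of a product of two determinants. This is a $d$-ary semi-algebraic relation whose complexity depends only on $d$, so Corollary \ref{cor} gives the following.

\begin{theorem}
For every $d\geq 3$ there is a constant $C=C(d)$ such that for all $s,n\geq d+1$,
$$OSH_d(s,n)\leq\twr_{d-1}\left((s+\log n)^C\right).$$
\end{theorem}

\section{Lower bound constructions}\label{lowersec}

\subsection{A Ramsey graph over a finite field}

The construction and the counting argument in this subsection are from Brada\v c's paper \cite{bradac}, where the step that reaches the exponent $s-1$ is credited to an OpenAI model. We need the explicit form of the graph, so we include a proof.

\begin{lemma}[\cite{bradac}]\label{flags}
Fix $s\geq 3$, let $q$ be a sufficiently large prime, and let $N=q^{s-1}$. There are nonzero vectors $a_1,b_1,\ldots,a_N,b_N\in\FF_q^s$ with the following property. The graph $\Gamma$ on $[N]$ in which $i<j$ are adjacent if and only if
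$$\langle a_i,b_j\rangle=0\quad\mbox{and}\quad\langle a_j,b_i\rangle\neq 0$$
is $K_s$-free and has $\alpha(\Gamma)\leq q\log^2q$.
\end{lemma}

\begin{proof}
We regard nonzero vectors up to scaling, as projective points. A subspace of dimension $j$ contains at most $2q^{j-1}$ points. A \emph{flag} is a pair of points $(a,b)$ with $\langle a,b\rangle=0$; the number of flags lies between $q^{2s-3}$ and $4q^{2s-3}$. Choose the flags $(a_i,b_i)$ independently and uniformly at random.

Suppose that $\Gamma$ has a clique of size $s$, and renumber its vertices in order as $1,\ldots,s$. For $j<s$, the vector $a_{j+1}$ is orthogonal to $b_{j+1},\ldots,b_s$ but not to $b_j$. Hence $b_1,\ldots,b_s$ is a basis of $\FF_q^s$. But $a_1\neq 0$ is orthogonal to all of these vectors, a contradiction.

For sets of points $A$ and $B$, let $e(A,B)$ be the number of flags in $A\times B$. The orthogonality matrix of the points is regular, and its nontrivial eigenvalues have absolute value $q^{(s-2)/2}$. So the expander mixing lemma gives
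\begin{equation}\label{mixing}
\big|e(A,B)-\theta|A||B|\big|\leq\sqrt{q^{s-2}|A||B|},\qquad\mbox{where }\ \frac1{2q}\leq\theta=\frac{q^{s-1}-1}{q^s-1}\leq\frac1q.
\end{equation}

Call a sequence of flags \emph{free} if no two of its terms are adjacent under the rule in the statement. We count free sequences one term at a time. Given a free sequence $(a_i,b_i)$, define for each point $y$
$$W(y)=\mbox{span}\{b_i:\langle a_i,y\rangle=0\}.$$
Let $Z_j=\{y:\dim W(y)=j\}$ and $U_j=Z_0\cup\cdots\cup Z_j$. If a flag $(a,b)$ extends the sequence to a free one, then $a$ is orthogonal to $W(b)$. In particular, $b\in Z_r$ for some $r\leq s-1$. For this $r$, fix an index $j\leq r$ maximizing $|Z_j|$, and write $Z=Z_j$. Then $|Z|\geq|Z_r|>0$ and $|Z|\geq|U_j|/s$. There are three kinds of extensions with $b\in Z_r$.

\medskip

\noindent\emph{Case 1.} The point $a$ is orthogonal to fewer than $|Z|/(4q)$ points of $Z$. If $A$ is the set of all points with this property, then (\ref{mixing}) gives $|A||Z|\leq 16q^s$. Using (\ref{mixing}) again, the number of such extensions is at most $e(A,Z_r)\leq 20q^{s-1}$.

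\medskip

\noindent\emph{Case 2.} We have $b\in W(y)$ for at least $|Z|/(8q)$ points $y\in Z$. By double counting, there are at most $16q^j\leq 16q^r$ choices for $b$. For each of them, at most $2q^{s-r-1}$ points $a$ are orthogonal to $W(b)$. This gives at most $32q^{s-1}$ extensions.

\medskip

\noindent\emph{Case 3.} Neither of the above holds. Then at least $|Z|/(8q)$ points $y\in Z$ satisfy $\langle a,y\rangle=0$ and $b\notin W(y)$. These points leave $U_j$ when $(a,b)$ is appended, so $|U_j|$ drops by at least a $1/(8sq)$ fraction. The sets $U_0,\ldots,U_{s-1}$ never grow, so this case occurs $O(q\log q)$ times along any free sequence.

\medskip

Let $h=\lceil q\log^2q\rceil$. Choosing first the positions at which Case 3 occurs, we see that the number of free sequences of length $h$ is at most
$$2^h\left(4q^{2s-3}\right)^{O(q\log q)}\left(52sq^{s-1}\right)^h\leq\left(Cq^{s-1}\right)^h,$$
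where $C=C(s)$. Hence the expected number of independent sets of size $h$ in $\Gamma$ is at most $\binom Nh(Cq^{2-s})^h\leq(eCq/h)^h<1$.
\end{proof}

\subsection{Thinning a graph with random labels}

We will keep only those edges of $\Gamma$ that can be verified by real polynomial inequalities, with the help of labels attached to the vertices. The next lemma shows that the independence number stays small. Its proof combines the container method of Kleitman and Winston \cite{kw} with dependent random choice \cite{fs}.

\begin{lemma}\label{labels}
Let $G$ be a graph on $N$ vertices with $\alpha(G)\leq h$, where $h$ is an integer, and let $\Lambda$ be a set of $w\geq 2$ labels. For each edge $e$ of $G$, let $F_e$ be a graph on $\Lambda$ with $\alpha(F_e)\leq\kappa w$. Suppose that $r$ and $J$ are positive integers with
$$\kappa^rN^2\leq 1\qquad\mbox{and}\qquad\left(4w^{-1/(2r)}\right)^J\leq 1/N.$$
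Then there are maps $\lambda_1,\ldots,\lambda_J:V(G)\to\Lambda$ with the following property. The spanning subgraph $G'$ consisting of the edges $e=uv$ such that $\lambda_k(u)\lambda_k(v)\in F_e$ for some $k\in[J]$ has $\alpha(G')<2w^4(h+2)$.
\end{lemma}

\begin{proof}
Let $m=2w^4(h+2)$ and $\gamma=w^{-1/r}$. For a set $S$ of $m$ vertices, call a map $\lambda:S\to\Lambda$ \emph{bad} if no edge $e=uv$ of $G[S]$ has $\lambda(u)\lambda(v)\in F_e$. We claim that a uniformly random map is bad with probability at most $(4\sqrt\gamma)^m$. This proves the lemma. Indeed, if $\lambda_1,\ldots,\lambda_J$ are chosen independently and uniformly, then the expected number of independent sets of size $m$ in $G'$ is at most $\binom Nm(4\sqrt\gamma)^{Jm}\leq\binom NmN^{-m}<1$.

To prove the claim, define a graph $H$ on $S\times\Lambda$ by joining $(u,x)$ and $(v,y)$ when $uv$ is an edge of $G$ and $xy\in F_{uv}$. A bad map $\lambda$ gives an independent set $I=\{(v,\lambda(v)):v\in S\}$ of $H$. For $T\subset S\times\Lambda$, let $C(T)$ be the set of vertices of $H$ with no neighbor in $T$. Let $C'(T)$ be the set of vertices in $C(T)$ with fewer than $w^2$ neighbors in $C(T)$.

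Start with $T=\emptyset$. As long as some member of $I$ has at least $w^2$ neighbors in $C(T)$, add it to $T$. Each step removes at least $w^2$ vertices from $C(T)$, so the process ends with $|T|\leq m/w$ and $I\subset C'(T)$. The number of subsets of $S\times\Lambda$ of size at most $m/w$ is at most $(ew^2)^{m/w}\leq 4^m$. It therefore suffices to show that each set $C'(T)$ accounts for at most $\gamma^{m/2}w^m$ maps.

Fix $T$, and let $L_v=\{x:(v,x)\in C'(T)\}$ and $S_1=\{v\in S:|L_v|\geq\gamma w\}$. If $|S_1|<m/2$, then $\prod_{v\in S}|L_v|\leq\gamma^{m/2}w^m$, as required. So suppose that $|S_1|\geq m/2$.

Call an edge $uv$ of $G[S_1]$ \emph{live} if $xy\in F_{uv}$ for some $x\in L_u$ and $y\in L_v$. By the definition of $C'(T)$, each vertex lies in fewer than $w^3$ live edges. Hence some set $S_2\subset S_1$ with $|S_2|\geq m/(2w^3)=w(h+2)$ spans no live edge. For each edge $uv$ of $G[S_2]$, the set $L_u\cap L_v$ is independent in $F_{uv}$, and so $|L_u\cap L_v|\leq\kappa w$.

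Now choose $r$ labels independently and uniformly, and let $S_3$ consist of the vertices $v\in S_2$ for which $L_v$ contains all of them. The expected size of $S_3$ is at least $\gamma^r|S_2|\geq h+2$. The expected number of edges of $G[S_3]$ is at most $\kappa^rN^2\leq 1$. Deleting one vertex from each such edge leaves, for some choice of the labels, an independent set of $G$ of size at least $h+1$. This contradiction proves the claim.
\end{proof}

\subsection{From $\FF_q$ to $\RR$}

We next express inner products over $\FF_q$ by integer inner products that are not much larger than $q$. The device is the digit decomposition familiar from lattice-based cryptography (see \cite{bgv}).

\begin{lemma}\label{real}
For integers $s\geq 3$ and $K\geq 2$ there are $d$ and $t$ such that, for every sufficiently large prime $q$, there is a $K_s$-free semi-algebraic graph $G'$ of complexity at most $t$ on $q^{s-1}$ points of $\RR^d$ with $\alpha(G')<q^{1+21/K}$.
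\end{lemma}

\begin{proof}
Let $g=\lceil q^{1/K}\rceil$ and $Q=sKg$. Since $q$ is large, $Q\leq q$. Identify $\FF_q$ with $\{0,\ldots,q-1\}$. For $a,b\in\FF_q^s$, define integer vectors $\hat a,\hat b$ with coordinates indexed by the pairs $(\nu,k)$, where $1\leq\nu\leq s$ and $0\leq k<K$. The $(\nu,k)$-coordinate of $\hat a$ is the coefficient of $g^k$ in the base $g$ expansion of the $\nu$th coordinate of $a$. The $(\nu,k)$-coordinate of $\hat b$ is $g^k$ times the $\nu$th coordinate of $b$, reduced modulo $q$. Then
$$\hat a\cdot\hat b\equiv\langle a,b\rangle\pmod q\qquad\mbox{and}\qquad 0\leq\hat a\cdot\hat b<Qq.$$

Take $\Gamma$ and $N=q^{s-1}$ from Lemma \ref{flags}. For $i<j$, write $u=\hat a_i\cdot\hat b_j$ and $v=\hat a_j\cdot\hat b_i$. Thus $ij$ is an edge of $\Gamma$ exactly when $q\mid u$ and $q\nmid v$. Our set of labels is
$$\Lambda=\{0,\ldots,Q-1\}\times\{0,\ldots,Q^2-1\}^2,$$
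which has size $w=Q^5$. Join two labels in the graph $F_{ij}$ if their difference $(\xi,\eta,\zeta)$ satisfies
\begin{equation}\label{cert}
u\xi=q\eta\qquad\mbox{and}\qquad 0<|v\xi-q\zeta|<q.
\end{equation}
This condition does not depend on the order of the two labels. We make two observations.

First, if $F_{ij}$ has an edge, then $ij\in\Gamma$. Indeed, the second part of (\ref{cert}) shows that $q$ divides neither $v$ nor $\xi$, and the first part then shows that $q\mid u$.

Second, if $ij\in\Gamma$, then $\alpha(F_{ij})\leq 4Q^4$. To see this, map each label $(x,y,z)$ to
$$\left(ux/q-y,\ \lfloor vx/q\rfloor-z\right).$$
Both entries are integers of absolute value less than $Q^2$, so there are at most $4Q^4$ images. Consider two distinct labels with the same image, and let $(\xi,\eta,\zeta)$ be their difference. Then $u\xi=q\eta$ and $|v\xi-q\zeta|<q$. Moreover $\xi\neq 0$, since the image and $x$ determine $y$ and $z$. As $0<|\xi|<q$ and $q\nmid v$, we have $v\xi-q\zeta\neq 0$. So the two labels are adjacent in $F_{ij}$.

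We apply Lemma \ref{labels} to $\Gamma$ with $h=\lceil q\log^2q\rceil$, $\kappa=4/Q\leq q^{-1/K}$, $r=2sK$, and $J=s^2K^2$. Its hypotheses hold for large $q$, because $\kappa^r\leq q^{-2s}$ and
$$4w^{-1/(2r)}\leq 4q^{-5/(4sK^2)}\leq q^{-1/(sK^2)}.$$
We obtain maps $\lambda_1,\ldots,\lambda_J$ and a spanning subgraph $G'$ of $\Gamma$ with
$$\alpha(G')<2Q^{20}(h+2)<q^{1+21/K}.$$
Being a subgraph of $\Gamma$, the graph $G'$ is $K_s$-free.

Represent the vertex $i$ by the point
$$\left(i,\hat a_i,\hat b_i,\lambda_1(i),\ldots,\lambda_J(i)\right)\in\RR^{1+2sK+3J}.$$
By the first observation, $i<j$ are adjacent in $G'$ if and only if $\lambda_k(i)-\lambda_k(j)$ satisfies (\ref{cert}) for some $k\in[J]$; there is no need to test separately that $ij\in\Gamma$. Together with a comparison of the first coordinates, this is a Boolean combination of $O(J)$ polynomial inequalities of degree at most $3$. The prime $q$ enters only as a coefficient.
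\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
Choose $K$ with $(s-1)/(1+21/K)>s-1-\epsilon$, and let $x=n^{1/(1+21/K)}$. By Bertrand's postulate, there is a prime $q$ with $x/2\leq q\leq x$. For large $n$, Lemma \ref{real} gives $R_2^{d,t}(s,n)>q^{s-1}\geq n^{s-1-\epsilon}$.
\end{proof}

\subsection{Stepping up}

The last ingredient is the stepping-up lemma of Jin and Tomon, which builds on \cite{cfpss}. We include a short proof.

\begin{lemma}[\cite{jt}]\label{step}
For all $d,t$ there are $d',t'$ such that the following holds. If $G$ is a $K_{s-1}$-free semi-algebraic graph of complexity at most $t$ on $N$ points of $\RR^d$, then there is a ternary semi-algebraic relation of complexity at most $t'$ on $2^N$ points of $\RR^{d'}$ with no clique of size $s$ and no independent set of size greater than $(N+1)^{\alpha(G)}$.
\end{lemma}

\begin{proof}
Let $p_1,\ldots,p_N$ be the vertices of $G$, and identify $p_i$ with $i$. Order $\{0,1\}^N$ lexicographically, and let $\delta(u,v)$ be the first position in which $u$ and $v$ differ. For $u<v<w$, the numbers $i=\delta(u,v)$ and $j=\delta(v,w)$ are distinct. Declare $\{u,v,w\}$ to be an edge if $i<j$ and $ij\in G$.

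Suppose that $u_1<\cdots<u_s$ is a clique. The numbers $\delta_i=\delta(u_i,u_{i+1})$ increase, so $\delta(u_i,u_j)=\delta_i$ for $i<j$. The edges $\{u_i,u_j,u_{j+1}\}$ then show that $\delta_1,\ldots,\delta_{s-1}$ is a clique of $G$, which is impossible.

Now let $X$ be an independent set, viewed as a tree. For $u\in X$, consider the splits $(A_0,A_1)$ of $X$ with $u\in A_1$, and let $I(u)$ be the set of digit positions at which they occur. If $i<j$ lie in $I(u)$, then a point on side $0$ of the first split, a point on side $0$ of the second split, and $u$ form a non-edge, so $ij\notin G$. Thus $I(u)$ is independent in $G$. For distinct $u,v\in X$, the position $\delta(u,v)$ lies in exactly one of $I(u)$ and $I(v)$. Hence $|X|$ is at most the number of independent sets of $G$, which is at most $(N+1)^{\alpha(G)}$.

It remains to realize the relation. After adding a coordinate, we may assume that the first coordinate of $p_i$ is $i$. After adding a small positive constant to each polynomial defining $G$, we may assume that none of them vanishes at a pair $(p_i,p_j)$. For small $\theta>0$, represent $u$ by the point
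$$(x_u,y_u)=\sum_{i=1}^Nu(i)\,\theta^i\,(1,p_i),$$
where $u(i)$ is the $i$th digit of $u$. Then $u<v$ if and only if $x_u<x_v$, and
$$\pi(u,v):=\frac{y_v-y_u}{x_v-x_u}\longrightarrow p_{\delta(u,v)}\qquad\mbox{as }\theta\to 0.$$
So for small $\theta$, a triple $u<v<w$ is an edge if and only if $\pi(u,v)$ has a smaller first coordinate than $\pi(v,w)$, and these two points satisfy the formula defining $G$. Clearing denominators gives a description of bounded complexity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Choose $K$ with $(s-2)/(1+22/K)>s-2-\epsilon$. Let $x=(\log n)^{1/(1+22/K)}$, and take a prime $q$ with $x/2\leq q\leq x$. Lemma \ref{real}, applied with $s-1$ in place of $s$, gives a $K_{s-1}$-free semi-algebraic graph $G$ on $N=q^{s-2}$ points with $\alpha(G)<q^{1+21/K}$. For large $n$,
$$\alpha(G)\log(N+1)<q^{1+22/K}\leq\log n.$$
By Lemma \ref{step}, there are $d$ and $t$ depending only on $s$ and $K$ such that, for large $n$,
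$$R_3^{d,t}(s,n)>2^{q^{s-2}}\geq 2^{(\log n)^{s-2-\epsilon}}.\qedhere$$
\end{proof}

\section{Concluding remarks}

\noindent\textit{1. Fixed complexity.} In Theorems \ref{lower} and \ref{graphs}, the parameters $d$ and $t$ grow as $\epsilon$ tends to zero. We have not determined the exponent for an individual pair $(d,t)$, and we do not know whether a single pair gives $R_3^{d,t}(s,n)=2^{(\log n)^{s-2+o(1)}}$. This is closely related to a question of Suk \cite{suk}, who asked whether $R_2^{d,t}(s,n)=O(n^{s-1-\epsilon})$ for some $\epsilon=\epsilon(d,t,s)>0$. Theorem \ref{graphs} shows that any such $\epsilon$ must tend to zero as $d$ and $t$ grow.

\bigskip

\noindent\textit{2. Higher uniformity.} Jin and Tomon \cite{jt} observed that further stepping up gives $R_k^{d,t}(s,n)\geq\twr_{k-1}((\log n)^{4/3-o(1)})$ for suitable $s,d,t$. So a power of $\log n$ is the right expression at the top of the tower in Corollary \ref{cor}. For $k\geq 4$ we do not know whether the exponent $s-k+1$ is optimal, because the usual stepping-up lemma roughly doubles the clique size.

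\end{document}
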